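\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\sF}{\mathscr F}
\newcommand{\sK}{\mathscr K}
\newcommand{\MB}{\mathcal M_{\mathrm B}}
\newcommand{\J}{\mathsf J}
\newcommand{\K}{\mathsf K}
\newcommand{\N}{\mathsf N}
\newcommand{\Q}{\mathsf Q}
\newcommand{\T}{\mathsf T}
\newcommand{\PP}{\mathsf P}
\newcommand{\Db}{\bar D}
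\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\GL}{GL}
\title[Nonabelian Hodge theory near a Lagrangian]{A nonabelian Hodge correspondence near a projective Lagrangian submanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $L$ be a projective Lagrangian submanifold, with a theta characteristic, of a holomorphic symplectic manifold $M$. We define harmonic bundles for $(M,L)$, which for $M=T^*L$ are those of Hitchin and Simpson. When the symplectic form is scaled to be large, every semisimple local system in a given compact part of the character variety of $L$ comes from a unique bounded harmonic bundle, and these embed fully faithfully into Lagrangian coherent sheaves on $M$. If $M$ is projective, one obtains exactly the polystable sheaves near $L$ with the Hilbert polynomial of a multiple of $K_L^{1/2}$, and the correspondence is a homeomorphism, singular points included. This establishes the generalized nonabelian Hodge correspondence envisaged by Kontsevich and Soibelman for semisimple objects near such a Lagrangian, in every rank and dimension.
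\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A harmonic bundle on a projective manifold $L$ is a Hermitian vector bundle with a unitary connection $A$ and an endomorphism-valued $(1,0)$-form $\theta$ such that $\zeta^{-1}\theta+d_A+\zeta\theta^*$ is flat for all $\zeta\in\C^*$. By theorems of Hitchin, Donaldson, Corlette and Simpson, harmonic bundles link semisimple local systems to polystable Higgs bundles with vanishing Chern classes~\cite{Hit87,Don87,Cor88,Sim92}. The resulting bijection is a homeomorphism of moduli spaces~\cite{Sim94b}.

A Higgs bundle is a coherent sheaf on $T^*L$ that is finite and flat over $L$. The theory thus describes Lagrangian sheaves on one particular holomorphic symplectic manifold. Kontsevich and Soibelman have proposed that it has a counterpart, with Betti, de Rham, Dolbeault and harmonic objects, for other holomorphic symplectic manifolds $M$; see~\cite{Kon17} and~\cite[Section~1.2]{KS24}. Their categories have local versions attached to a neighborhood of a Lagrangian $L\subset M$. If $L$ is smooth and $K_L$ has a square root, the local objects on the Betti and de Rham sides are local systems on $L$; compare~\cite{DS07}. The proposal is a program rather than a single conjecture, but in this case it poses a definite problem: \emph{find the harmonic objects, and show that they link semisimple local systems on $L$ to polystable sheaves on $M$ supported near $L$}.

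Besides cotangent bundles, harmonic objects are known for some flat surfaces, where they are periodic monopoles~\cite{Moc22}. The general local problem does not reduce to $T^*L$, because Weinstein's neighborhood theorem fails holomorphically. Already for a hyperplane section of a K3 surface the normal sequence does not split in general~\cite{BM87}. Donagi--Ein--Lazarsfeld degenerate moduli of sheaves on a K3 surface to Higgs moduli~\cite{DEL97}, and Zhao extends the degeneration to higher dimension~\cite{Zha25}. These degenerations do not attach a local system to a sheaf. Formal comparisons with quantization modules are studied by Mladenov~\cite{Mla26}.

Kapustin--Rozansky describe a neighborhood of $L$ by a Maurer--Cartan element $\mu$, a $(0,1)$-form with values in functions on the cotangent fibers~\cite[Section~5]{KR10}. On a curve, its Taylor coefficients are the higher Beltrami differentials of Fock--Thomas~\cite{FT21}. The closest analytic work is that of Kydonakis--Reid--Thomas~\cite{KRT23}. They introduce Hitchin-type equations on a curve for a principal nilpotent field $\Phi$ whose $(0,1)$ part is a polynomial in its $(1,0)$ part, and solve them near the Fuchsian locus. We use equations of the same shape, in any dimension and with no condition on the conjugacy class of $\Phi$.

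Throughout, $(M,\Omega)$ is a holomorphic symplectic manifold, $L\subset M$ is a connected projective Lagrangian submanifold of dimension $n\geq1$, and $\kappa$ is a line bundle with $\kappa^2\cong K_L$. Norms are taken with respect to a Fubini--Study form $\omega$ on $L$, with integral class. Lemma~\ref{lem:normal} gives a tubular neighborhood $e\colon\{|p|<\varepsilon_0\}\subset T^*L\to M$, holomorphic on the fibers, such that
\[
 e^*\Omega=d\bigl(p_i\,dz^i+\mu_j(x,p)\,d\bar z^j\bigr),\qquad \mu=O(|p|^2).
\]
Replacing $\Omega$ by $\Omega/t$ replaces $\mu$ by $\mu_t(x,p)=t^{-1}\mu(x,tp)$, and we set $\mu_0=0$.

A \emph{pair} $c=(A,\varphi)$ on a Hermitian bundle $E\to L$ consists of a unitary connection and a form $\varphi\in\Omega^{1,0}(\End E)$. Put $\Phi=\varphi+\mu_t(\varphi)$, where monomials are ordered symmetrically. We call $c$ \emph{$t$-harmonic} if
\[
 \nabla_\zeta=\zeta^{-1}\Phi+d_A+\zeta\Phi^*
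\]
is flat for all $\zeta\in\C^*$. Its monodromy $\rho(c)$ is that of $\nabla_1$. When the components of $\varphi$ commute, as they do for such a pair, $\sigma(c)$ denotes the largest norm of a joint eigenvalue of $\varphi$ over $L$.

Fix a rank $r$ and a radius $R>0$. Let $\sK$ be the compact set of $0$-harmonic pairs of rank at most $r$ with $\sigma\leq R+1$, and fix $C>\max_{\sK}\sup|\varphi|$. Let $\cH_t$ be the space of unitary isomorphism classes of $t$-harmonic pairs of rank $r$ with $\sigma<R$ and $\sup|\varphi|\leq C$, with the $C^\infty$ topology. The bound $C$ makes $\mu_t(\varphi)$ converge. Any two choices of $C$ give the same space for small $t$, by Lemma~\ref{lem:bound}.

\subsection{Local systems and harmonic pairs}
Let $\MB$ be the $\GL_r(\C)$-character variety of $\pi_1(L)$. For $\rho\in\MB$, let $\sigma_0(\rho)$ be the value of $\sigma$ on the classical harmonic bundle of $\rho$. The function $\sigma_0$ is continuous and proper.

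\begin{alphthm}\label{thm:A}
For all small $t>0$, monodromy is a homeomorphism from $\cH_t$ onto an open set $\mathcal U_t\subset\MB$. For each $\epsilon>0$ and all sufficiently small $t$,
\[
 \{\sigma_0\leq R-\epsilon\}\subset\mathcal U_t\subset\{\sigma_0<R+\epsilon\}.
\]
\end{alphthm}

Two difficulties prevent a direct use of the implicit function theorem. For $n\geq2$ the equations are overdetermined. We solve only their contraction with $\omega$, and recover the rest from a version of the Siu--Sampson argument~\cite{Siu80,Sam86} in which the Maurer--Cartan equation replaces the type decomposition (Theorem~\ref{thm:vanishing}). Moreover, the linearized operator has arbitrarily small eigenvalues near reducible representations. We obtain a uniform range of $t$ by a minimization argument that needs no bound on its inverse (Proposition~\ref{prop:existence}).

\subsection{Lagrangian sheaves and their moduli}
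\begin{alphthm}\label{thm:B}
For all small $t>0$, a $t$-harmonic pair $c$ of rank at most $r$ with $\sup|\varphi|\leq C$ defines a Cohen--Macaulay coherent sheaf $\sF(c)$ on $M$. Its support is the compact Lagrangian subvariety formed by the points $e(x,tp)$, where $p$ is a joint eigenvalue of $\varphi(x)$. There are natural isomorphisms
\[
 \Hom_M\bigl(\sF(c_1),\sF(c_2)\bigr)\cong\Hom_{\pi_1(L)}\bigl(\rho(c_1),\rho(c_2)\bigr).
\]
\end{alphthm}

Now suppose that $M$ is a smooth projective variety with an ample line bundle $H$. We need $\Omega$ only on a Euclidean neighborhood of $L$, so this includes quasi-projective symplectic varieties. Put $P_\kappa(m)=\chi(L,\kappa\otimes H^m)$, and let $\cN$ be the moduli space of Gieseker semistable sheaves on $M$ with Hilbert polynomial $rP_\kappa$. Let $\cN_\varepsilon\subset\cN$ be the open set of sheaves supported in $e(\{|p|<\varepsilon\})$.

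\begin{alphthm}\label{thm:C}
For all small $t>0$, the sheaves $\sF(c)$, $c\in\cH_t$, are polystable, and $c\mapsto\sF(c)$ is a homeomorphism $\cH_t\to\cN_{tR}$. The composite homeomorphism $\mathcal U_t\cong\cN_{tR}$ matches irreducible local systems with stable sheaves and preserves automorphism groups.
\end{alphthm}

\begin{alphthm}\label{thm:D}
Let $Z\subset\cN$ be the locus of sheaves set-theoretically supported on $L$. Then $Z$ has an open neighborhood in $\cN$ homeomorphic to $\MB$, and $Z$ is homotopy equivalent to $\MB$.
\end{alphthm}

These results are local near $L$ and concern semisimple objects. We do not treat singular Lagrangians or the global and derived forms of the program.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} constructs the normal form and introduces flat and integrable pairs. Section~\ref{sec:vanishing} proves the vanishing theorem for both kinds of pairs. Section~\ref{sec:metrics} solves the two contracted equations and proves Theorem~\ref{thm:A}. Section~\ref{sec:sheaves} converts pairs into sheaves and proves Theorem~\ref{thm:B}. Section~\ref{sec:moduli} proves Theorems~\ref{thm:C} and~\ref{thm:D}.

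\section{Preliminaries}\label{sec:prelim}
This section recalls the classical theory and sets up its deformation. In every statement the rank and the stated bounds are fixed first. The words ``small $t$'' and the constants in $O(t)$ refer to these bounds. We fix a Sobolev exponent $q>2n$.

\subsection{Classical harmonic bundles}
We use the following results of Corlette and Simpson~\cite[Theorems~1--2 and Lemma~2.8]{Sim92}, \cite[Section~7]{Sim94b}. For the inequality in (3), see also~\cite{Lan15}. Slopes are taken with respect to an ample class $H$ on $L$.

\begin{thm}\label{thm:classical}\leavevmode
\begin{enumerate}
\item Monodromy is a homeomorphism from the space of $0$-harmonic pairs of rank $r$ onto $\MB$, and $\sigma_0$ is proper. Scaling the Higgs field defines a continuous action of $\R_{>0}$ on $\MB$, with $\sigma_0(s\cdot\rho)=s\,\sigma_0(\rho)$.
\item A Higgs bundle underlies a $0$-harmonic pair if and only if it is a direct sum of slope stable Higgs bundles with vanishing rational Chern classes.
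\item A slope semistable reflexive Higgs sheaf with $\ch_1\cdot H^{n-1}=0$ has $\ch_2\cdot H^{n-2}\leq0$. If equality holds, it is an iterated extension of slope stable Higgs bundles with vanishing rational Chern classes.
\end{enumerate}
\end{thm}

\subsection{A normal form}
The next lemma is a convergent form of the description in~\cite{KR10}. We write $(z,p)$ for the usual coordinates on $T^*L$.

\begin{lem}\label{lem:normal}
There is a real analytic diffeomorphism $e$ from a disc bundle $\{|p|<\varepsilon_0\}\subset T^*L$ onto a neighborhood of $L$ in $M$, equal to the identity on $L$ and holomorphic on the fibers, with $e^*\Omega=d(p_i\,dz^i+\mu_j\,d\bar z^j)$. The form $\mu=\mu_j(x,p)\,d\bar z^j$ is globally defined, real analytic, holomorphic in $p$, and $O(|p|^2)$.
\end{lem}

\begin{proof}
Choose a real analytic Hermitian metric on $M$~\cite{Gra58}, and let $\Gamma(w,\bar w)$ be the Christoffel symbols of its Chern connection. For $x\in L$, the symbols $\Gamma(w,\bar x)$ define a holomorphic connection near $x$. Its exponential map is a holomorphic chart $(T_xM,0)\to(M,x)$, and Moser's argument with the radial homotopy corrects it to a Darboux chart. Both steps are real analytic in $x$. Restrict these charts to a real analytic Lagrangian complement $\nu$ of $TL$ in $TM|_L$. This gives a tubular neighborhood $e'$ whose fibers are holomorphic Lagrangian discs.

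Let $v$ be linear coordinates on the fibers of $\nu$. The form $e'^*\Omega$ has coefficients holomorphic in $v$, has no terms in $d\bar v$ or $dv\wedge dv$, and restricts to zero on the zero section. Its radial primitive is therefore $p_i(x,v)\,dz^i+\mu_j(x,v)\,d\bar z^j$, with coefficients holomorphic in $v$. The part linear in $v$ is $\iota_v\Omega|_{TL}$, which has type $(1,0)$ and identifies $\nu$ with $T^*L$. Hence $p$ can be used as the fiber coordinate, and $\mu=O(|p|^2)$.
\end{proof}

For $t\in\C$, put $\lambda_t=p_i\,dz^i+\mu_{t,j}\,d\bar z^j$. Let $M_t$ be $\{|tp|<\varepsilon_0\}$ with the complex structure $T^{0,1}M_t=\ker d\lambda_t$. Then $M_0=T^*L$, and for $t\neq0$ the map $(x,p)\mapsto e(x,tp)$ identifies $M_t$ with the tubular neighborhood. The kernel of $d\lambda_t$ has rank $2n$. Solving for its $dz$ and $dp$ components shows that it is spanned by the $\partial/\partial\bar p_i$ and by
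\[
 \xi_j=\frac{\partial}{\partial\bar z^j}-\frac{\partial\mu_{t,j}}{\partial p_i}\frac{\partial}{\partial z^i}+\frac{\partial\mu_{t,j}}{\partial z^i}\frac{\partial}{\partial p_i}.
\]
The $d\bar z$ components of $\iota_{\xi_j}d\lambda_t=0$ then give the Maurer--Cartan equation
\begin{equation}\label{eq:MC}
 \{f_j,f_k\}=0,\qquad f_j=p_{\bar j}-\mu_{t,j}(x,p).
\end{equation}
Here $p_{\bar j}$ is an independent variable conjugate to $\bar z^j$. Indices $a,b$ run over $1,\dots,n,\bar1,\dots,\bar n$, and $\{f,g\}=\partial_{p_a}f\,\partial_ag-\partial_af\,\partial_{p_a}g$.

\subsection{The deformed type decomposition}
Write
\[
 \mu_{t,j}=\sum_{k\geq2}t^{k-1}\mu_j^{i_1\dots i_k}(x)\,p_{i_1}\cdots p_{i_k}
\]
with symmetric coefficients. By Cauchy's estimates the coefficients grow at most exponentially in $k$, in each $C^l$ norm. Substituting bounded matrices $\varphi_i$ for the $p_i$ thus gives a convergent series $\mu_t(\varphi)$, which is $O(t)$ together with its derivatives in $(x,\varphi)$.

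Let $\T'\subset\End E\otimes\Lambda^1_\C$ be the image of the derivative of $\varphi\mapsto\Phi$ at $\varphi$, and let $\T''$ consist of the adjoints of its elements. These subbundles are $O(t)$-close to the $(1,0)$- and $(0,1)$-forms, so they are complementary. Let $\J$ be $i$ on $\T'$ and $-i$ on $\T''$. Since $\varphi\mapsto\Phi$ commutes with conjugation,
\begin{equation}\label{eq:equiv}
 [\Phi,u]\in\T',\qquad[\Phi^*,u]\in\T''\qquad(u\in\End E).
\end{equation}
For one-forms put $\langle\alpha,\beta\rangle=\int_L\tr(\alpha\wedge\beta^*)\wedge\omega^{n-1}/(n-1)!$. At $t=0$, $\langle\J\alpha,\beta\rangle$ is the $L^2$ product $(\alpha,\beta)$. Hence, for small $t$,
\begin{equation}\label{eq:positive}
 \Real\langle\J\alpha,\alpha\rangle\geq\tfrac12\|\alpha\|^2 .
\end{equation}
In particular, $i\langle\alpha,\alpha\rangle$ is positive definite on $\T'$ and negative definite on $\T''$.

Every connection on $E$ differs from a unique unitary connection by a section of $\T'$. Indeed, its Hermitian part is $\alpha+\alpha^*$ for a unique $\alpha\in\T'$, and one subtracts $2\alpha$.

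\subsection{Flat and integrable pairs}\label{sec:pairs}
The curvature of $\nabla_\hbar$ is $\hbar^{-2}\Theta$, where $\Theta=\sum_{k=0}^4\hbar^k\Theta_k$ and
\begin{equation}\label{eq:Theta}
\begin{gathered}
 \Theta_0=\Phi\wedge\Phi,\qquad\Theta_1=d_A\Phi,\qquad\Theta_2=F_A+[\Phi,\Phi^*]=-\Theta_2^*,\\
 \Theta_3=\Theta_1^*,\qquad\Theta_4=-\Theta_0^*.
\end{gathered}
\end{equation}

A pair is \emph{flat} if $\nabla_1=d_A+\psi$ is flat, where $\psi=\Phi+\Phi^*$. Equivalently,
\begin{equation}\label{eq:flat}
 \Theta_1^*=-\Theta_1,\qquad\Theta_2=\Theta_0^*-\Theta_0 .
\end{equation}
On bounded sets the map $\varphi\mapsto\psi$ is $C^1$-close to a linear isomorphism. A flat pair is therefore determined by $\nabla_1$ and the metric.

Next suppose that the $\varphi_i$ commute. Trivialize $\kappa$ by $(dz^1\cdots dz^n)^{1/2}$, and write $\nabla_a$ for the components of $d_A$. For a section $s$ of $E\otimes\kappa$, put
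\begin{equation}\label{eq:Dbar}
\begin{split}
 \Db_js=\nabla_{\bar j}s-\sum_{k\geq2}t^{k-1}\Bigl(&\mu_j^{i_1\dots i_k}\sum_{m=1}^k\varphi_{i_1}\cdots\varphi_{i_{m-1}}\nabla_{i_m}(\varphi_{i_{m+1}}\cdots\varphi_{i_k}s)\\
 &+\frac k2\bigl(\partial_{i_1}\mu_j^{i_1\dots i_k}\bigr)\varphi_{i_2}\cdots\varphi_{i_k}s\Bigr).
\end{split}
\end{equation}
For $\mu$ linear in $p$ on a curve, $\Phi$ and $\Db$ would be, apart from the last term, the Beltrami coordinates for Higgs pairs used in~\cite[Section~6.1]{Cao26}.

The operator $\Db=d\bar z^j\Db_j$ is independent of the coordinates. To see this, rewrite~\eqref{eq:Dbar} using a torsion-free holomorphic connection with symbols $\Gamma$. The derivatives of the $\varphi_i$ and of $s$ change the first term in parentheses by
\[
 -\Bigl(\tbinom k2\Gamma^l_{i_1i_2}\varphi_l+\tfrac k2\Gamma^l_{li_1}\varphi_{i_2}\Bigr)\mu_j^{i_1\dots i_k}\varphi_{i_3}\cdots\varphi_{i_k}s,
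\]
and the divergence in the second term changes by the opposite amount.

Formula~\eqref{eq:Dbar} makes sense for any connection and is covariant under complex gauge transformations. Adding a form $a$ to the connection changes $\Db$ by $a^{0,1}-(d\mu_t)_\varphi(a^{1,0})$, which vanishes exactly when $a\in\T'$. Thus, for given $\varphi$ and metric, every first-order operator with the symbol of~\eqref{eq:Dbar} comes from a unique unitary connection.

A pair is \emph{integrable} if
\begin{equation}\label{eq:integrable}
 [\varphi_i,\varphi_k]=0,\qquad[\Db_j,\varphi_i]=(\partial_i\mu_{t,j})(\varphi),\qquad[\Db_j,\Db_k]=0 .
\end{equation}
The first equation gives $\Theta_0=0$. The second is equivalent to the Leibniz rule
\begin{equation}\label{eq:leibniz}
 [\Db_j,g(\varphi)]=(\xi_jg)(\varphi)
\end{equation}
for all functions $g(x,p)$ polynomial in $p$, because~\eqref{eq:Dbar} gives this rule for functions of $x$. A \emph{morphism} of integrable pairs is a bundle map intertwining $\varphi$ and $\Db$.

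We allow flat pairs with $(A,\varphi)\in W^{1,q}\times W^{1,q}$ and integrable pairs with $(A,\varphi)\in W^{1,q}\times W^{2,q}$. Complex $W^{2,q}$ gauge transformations near the identity act on flat pairs by conjugating $\nabla_1$, and on integrable pairs by conjugating $(\varphi,\Db)$. In both cases we write $c^g$. With $\eta=i(\Phi-\Phi^*)$, define a Hermitian endomorphism
\[
 \K(c)=\begin{cases}\Lambda d_A\eta=2i\Lambda\Theta_1&\text{for flat pairs,}\\ -i\Lambda\Theta_2&\text{for integrable pairs.}\end{cases}
\]

\section{A vanishing theorem}\label{sec:vanishing}
We show that $\K=0$ forces $\Theta=0$. For $t=0$, the first nonzero coefficient of $\Theta$ has type $(2,0)$ and the next has no $(0,2)$ part. For small $t$ this remains true up to errors that are linear in those two coefficients.

\subsection{Commutator identities}
The expansion of a commutator in $\hbar$ below is in the spirit of Gabber's proof of involutivity~\cite{Gab81}.

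\begin{lem}\label{lem:types}
Let $c$ be a pair of class $W^{1,q}\times W^{2,q}$, with given bounds on $|\varphi|$ and $|\nabla\varphi|$.
\begin{enumerate}
\item If $c$ is $t$-harmonic, then it is integrable.
\item Let $(X,Y)=(\Theta_\ell,\Theta_{\ell+1})$, where either $\ell=0$, or $c$ is integrable and $\ell=1$. Put $X^\circ=X-X^{2,0}$. Then
\begin{gather*}
 |X^\circ|\leq O(t)|X|,\qquad|\nabla X^\circ|\leq O(t)(|X|+|\nabla X|),\\
 |Y^{0,2}|\leq O(t)(|X|+|\nabla X|+|Y|).
\end{gather*}
\end{enumerate}
\end{lem}

\begin{proof}
Work in one of finitely many charts, with $\hbar$ a formal variable, and first let $c$ be smooth. The operators $\PP_a=\Phi_a+\hbar\nabla_a+\hbar^2(\Phi^*)_a$ satisfy
\[
 [\PP_a,\PP_b]=\Theta_{ab},\qquad[\PP_a,u]=\hbar\,\partial_au\quad\text{for functions }u.
\]
Define $g(x,\PP)$ by placing coefficients on the left and ordering monomials symmetrically, and set
\[
 \hat f_j=\PP_{\bar j}-\mu_{t,j}(x,\PP)-\tfrac\hbar2(\partial_i\partial_{p_i}\mu_{t,j})(x,\PP).
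\]
Then $\hat f_j=\hbar\Db_j+O(\hbar^2)$, where $\Db_j$ is given in this chart by~\eqref{eq:Dbar}, whether or not the $\varphi_i$ commute.

If the $\PP_a$ commuted, $\hat f_j$ would be the Weyl quantization of $f_j$ modulo $\hbar^2$. The Moyal bracket has no term of order $\hbar^2$, so~\eqref{eq:MC} would give
\[
 [\hat f_j,\hat f_k]\equiv0\pmod{\hbar^3},\qquad[\hat f_j,\PP_i]-\hbar(\partial_i\mu_{t,j})(x,\PP)\equiv0\pmod{\hbar^2}.
\]
In general, expand the two left sides and move all functions to the left. Modulo the stated powers of $\hbar$, the results are combinations of words in the $\PP_a$ which cancel once each word is sorted. Sorting by adjacent transpositions gives
\begin{align}
 \hbar^2[\Db_j,\Db_k]&\equiv\Theta_{\bar j\bar k}+\sum u\,W\Theta_{ab}W'\pmod{\hbar^3},\label{eq:comm1}\\
 \hbar\bigl([\Db_j,\varphi_i]-(\partial_i\mu_{t,j})(\varphi)\bigr)&\equiv\Theta_{\bar ji}+\sum u\,W\Theta_{ab}W'\pmod{\hbar^2}.\label{eq:comm2}
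\end{align}
Here $W,W'$ are words in the $\PP_a$. The scalar coefficients $u(x,t,\hbar)$ are divisible by $t$ and independent of $c$. The terms of order $t^d$ involve words of length at most $d+2$, and their number and coefficients grow at most exponentially in $d$. The sums therefore converge at each order in $\hbar$ and are $O(t)$. Applied to smooth sections, the coefficients of~\eqref{eq:comm1} and~\eqref{eq:comm2} are continuous from $W^{1,q}\times W^{2,q}$ to $L^q$, so the identities extend to this class.

If $\Theta=0$, they give~\eqref{eq:integrable}, which proves (1). In (2), we have $\Theta=\hbar^\ell X+\hbar^{\ell+1}Y+\cdots$, and both left sides vanish at order $\hbar^\ell$. Hence $X^\circ=B(X)$, where $B$ is a pointwise linear map depending on $(x,\varphi)$ that is $O(t)$ together with its derivatives. This gives the first two bounds. The left side of~\eqref{eq:comm1} also vanishes at order $\hbar^{\ell+1}$. At that order, each term of the sum contains either $Y$ and no derivative, or $X$ and at most one $\nabla_a$. Move $\nabla_a$ to the right and compare terms of order zero to get the third bound.
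\end{proof}

\subsection{The Hodge--Riemann argument}
At $t=0$, the two cases of the next theorem are the Siu--Sampson theorem and Simpson's flatness theorem; see~\cite[Section~1]{Sim92}.

\begin{thm}\label{thm:vanishing}
Let $c$ be a flat or integrable pair of class $W^{1,q}\times W^{2,q}$, with given bounds on $|\varphi|$ and $|\nabla\varphi|$. Suppose that $\ch_2(E)=0$ in real cohomology and $\K(c)=0$. If $t\geq0$ is small, then $c$ is $t$-harmonic.
\end{thm}

\begin{proof}
Apply Lemma~\ref{lem:types} with $\ell=0$ in the flat case and $\ell=1$ in the integrable case. By~\eqref{eq:Theta} and~\eqref{eq:flat} it suffices to prove $X=Y=0$. In both cases $Y^*=-Y$ and $\Lambda Y=0$, and $\Lambda F_A$ is bounded in terms of $|\varphi|$. If $n=1$, then $Y=0$ and $X=X^\circ$, so $X=0$. Assume $n\geq2$.

The Bianchi identity at order $\hbar^{\ell+1}$ is $d_AX+[\Phi,Y]=0$. Its $(2,1)$ part bounds $\bar\partial_AX^{2,0}$ by $|Y|$ and $|\nabla X^\circ|$. For a section $v$ of any unitary bundle on $L$ with curvature $F$,
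\[
 \|\nabla^{1,0}v\|^2-\|\nabla^{0,1}v\|^2=(i\Lambda F\,v,v).
\]
Taking $v=X^{2,0}$ gives $\|\nabla X\|\leq O(1)(\|X\|+\|Y\|+\|\nabla X^\circ\|)$. By Lemma~\ref{lem:types} the last term can be absorbed, and then
\begin{equation}\label{eq:errors}
 \|X^\circ\|+\|Y^{0,2}\|\leq O(t)(\|X\|+\|Y\|).
\end{equation}

The Hodge--Riemann relations for a two-form $\alpha$ read
\[
 \Q(\alpha):=\int_L\tr(\alpha\wedge\alpha^*)\wedge\frac{\omega^{n-2}}{(n-2)!}=\|\alpha^{2,0}\|^2+\|\alpha^{0,2}\|^2-\|\alpha^{1,1}\|^2+\|\Lambda\alpha\|^2 .
\]
By Chern--Weil theory, $\int_L\tr(\Theta\wedge\Theta)\wedge\omega^{n-2}$ vanishes identically in $\hbar$. Its coefficient of $\hbar^4$ gives
\[
 2\Q(\Theta_1)=\Q(\Theta_2)+2\Q(\Theta_0).
\]
In the integrable case $\Theta_0=0$. In the flat case, \eqref{eq:flat} and the vanishing of the coefficient of $\hbar^0$ give $\Q(\Theta_2)=2\Q(\Theta_0)$. In either case $2\Q(X)=\Q(Y)$. Now
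\[
 \Q(X)\geq\|X\|^2-2\|X^\circ\|^2,\qquad\Q(Y)=-\|Y\|^2+4\|Y^{0,2}\|^2 .
\]
Together with~\eqref{eq:errors}, this gives $2\|X\|^2+\|Y\|^2\leq O(t^2)(\|X\|^2+\|Y\|^2)$. Hence $X=Y=0$.
\end{proof}

\section{Harmonic metrics}\label{sec:metrics}
We first prove compactness and uniqueness for harmonic pairs. We then solve $\K=0$ for flat and integrable pairs by a single argument, and deduce Theorem~\ref{thm:A}.

\subsection{Regularity and morphisms}
\begin{lem}\label{lem:regular}
Fix a rank and a bound $C'$. There is $t_0>0$ such that, for $0\leq t\leq t_0$, every flat pair with $\sup|\varphi|\leq C'$ and $\K=0$ is $t$-harmonic and is real analytic in $\nabla_1$-flat frames. The set of all such $(t,c)$ is compact in the $C^\infty$ topology, modulo unitary isomorphism.
\end{lem}

\begin{proof}
Cover $L$ by finitely many small balls. On each, choose a flat frame, of class $W^{2,q}$, that is orthonormal at the center. In this frame the metric $h$ satisfies $\psi=-\frac12h^{-1}dh$, so $h$, $h^{-1}$ and $dh$ are bounded in terms of $C'$. The equation $\K=0$ becomes
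\[
 \Delta h+a_t(x,h,dh)\,\partial^2h=b_t(x,h,dh),
\]
with real analytic coefficients and $a_t=O(t)$. The interior $W^{2,q}$ estimate for $\Delta$ absorbs the second term. Schauder estimates then bound all derivatives of $h$ uniformly, and $h$ is analytic by~\cite{Mor58}. The transition matrices between the frames are constant and bounded, so compactness follows from the Arzel\`a--Ascoli theorem. Since $|\nabla\varphi|$ is now uniformly bounded, Theorem~\ref{thm:vanishing} applies.
\end{proof}

\begin{lem}\label{lem:bound}
Fix $C'$. For small $t$, a $t$-harmonic pair of rank at most $r$ with $\sup|\varphi|\leq C'$ and $\sigma\leq R$ satisfies $\sup|\varphi|<C$ and $\sigma_0(\rho(c))<R+1$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:regular}, a sequence of counterexamples with $t\to0$ would subconverge to a $0$-harmonic pair with $\sigma\leq R$. That pair satisfies both strict inequalities.
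\end{proof}

\begin{prop}\label{prop:morphisms}
Consider $t$-harmonic pairs with given bounds on the rank and on $|\varphi|$, with $t$ small.
\begin{enumerate}
\item Each such pair is an orthogonal direct sum of $t$-harmonic pairs with irreducible monodromy.
\item A bundle map between two such pairs is $\nabla_1$-flat if and only if it intertwines $\varphi$ and $\Db$.
\item Two such pairs with isomorphic monodromy are unitarily isomorphic.
\end{enumerate}
\end{prop}

\begin{proof}
For a flat pair and a Hermitian endomorphism $u$, integration by parts gives $(\K,u)=\langle\eta,d_Au\rangle$. By~\eqref{eq:equiv}, $[\eta,u]=\J[\psi,u]$. Thus, for a skew-Hermitian one-form $a$,
\begin{equation}\label{eq:eta}
 \langle\eta,[a,u]\rangle=\langle\J[\psi,u],a\rangle .
\end{equation}
Let $\Pi$ be the orthogonal projection onto a flat subbundle. Invariance under $\nabla_1$ means $(1-\Pi)d_A\Pi=-(1-\Pi)\psi\Pi$, and hence $d_A\Pi=-[[\psi,\Pi],\Pi]$. Therefore
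\[
 0=(\K,\Pi)=-\langle\J[\psi,\Pi],[\psi,\Pi]\rangle .
\]
By~\eqref{eq:positive} and~\eqref{eq:equiv}, $\Pi$ is parallel and commutes with $\Phi$. This proves (1).

For (2), regard the map as an endomorphism $u$ of the direct sum. Put $\alpha=d_Au$, $\beta=[\Phi,u]\in\T'$ and $\gamma=[\Phi^*,u]\in\T''$. Since $\nabla_\zeta$ is flat, $\int_L\tr(\nabla_\zeta u\wedge\nabla_\zeta u^*)\wedge\omega^{n-1}=0$ for all $\zeta$. The coefficients of $\zeta^{-1}$ and $\zeta^0$ give
\[
 \langle\beta,\alpha\rangle=\langle\alpha,\gamma\rangle,\qquad\langle\alpha,\alpha\rangle=\langle\beta,\beta\rangle+\langle\gamma,\gamma\rangle .
\]
If $u$ is flat, then $\alpha=-\beta-\gamma$, and the first identity gives $\langle\beta,\beta\rangle=\langle\gamma,\gamma\rangle$. If $u$ commutes with $\varphi$ and $\Db$, then $\beta=0$ and $\alpha\in\T'$, and the second gives $\langle\alpha,\alpha\rangle=\langle\gamma,\gamma\rangle$. The form $i\langle\cdot,\cdot\rangle$ has opposite signs on $\T'$ and $\T''$, so in both cases $\alpha=\beta=\gamma=0$. This vanishing in turn implies both conditions in (2). It is inherited by $u^*$, and so by the unitary polar factor of an isomorphism. This proves (3).
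\end{proof}

\subsection{The linearized equation}
For a flat or integrable pair $c$ and a Hermitian endomorphism $s$, let $\cL s$ be the derivative of $\K(c^{\exp\tau s})$ at $\tau=0$. Let $\mathfrak h_c$ be the space of parallel Hermitian endomorphisms commuting with $\varphi$.

\begin{lem}\label{lem:linear}
For bounded $\varphi$ and small $t$, the image of $\cL\colon W^{2,q}\to L^q$ is the orthogonal complement of $\mathfrak h_c$.
\end{lem}

\begin{proof}
In the flat case the variations are $\dot\psi=d_As$, $\dot A=[\psi,s]$ and $\dot\eta=\J\dot\psi$. Differentiating $(\K,u)=\langle\eta,d_Au\rangle$ and using~\eqref{eq:eta} gives
\[
 (\cL s,u)=\langle\J d_As,d_Au\rangle+\langle\J[\psi,u],[\psi,s]\rangle .
\]
In the integrable case $\dot\Phi=[\Phi,s]$. Also $\dot A$ is skew-Hermitian with $\dot A-d_As\in\T'$, so $\dot A=i\J d_As$. This gives
\[
 (\cL s,u)=\langle\J d_As,d_Au\rangle+2\Real\langle\J[\Phi,s],[\Phi,u]\rangle .
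\]
In both cases~\eqref{eq:equiv} and~\eqref{eq:positive} show that $\ker\cL=\mathfrak h_c$, and the formulas show that the image is orthogonal to $\mathfrak h_c$. The leading coefficients of $\cL$ are continuous and $O(t)$-close to those of $d_A^*d_A$. Its lower order terms have $L^q$ coefficients and are compact. So $\cL$ is Fredholm of index zero, and the lemma follows.
\end{proof}

\subsection{Existence}
We measure a pair by the unitarily invariant quantity
\[
 \N(c)=\|F_A\|_q+\|\varphi\|_\infty+\begin{cases}\|\nabla\varphi\|_q&\text{for flat pairs,}\\ \|\nabla\varphi\|_\infty+\|\nabla^2\varphi\|_q&\text{for integrable pairs.}\end{cases}
\]
Fix $\N_0$ larger than the maximum of both quantities on $\sK$. By compactness, only finitely many smooth bundles underlie members of $\sK$. Call a pair on one of these bundles \emph{admissible} if $\N(c)\leq\N_0+1$ and one of the following holds:
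\begin{enumerate}
\item[(i)] $c$ is flat, and the character of $\nabla_1$ satisfies $\sigma_0\leq R+1$;
\item[(ii)] $c$ is integrable, and $\sigma(c)\leq R+1$.
\end{enumerate}

\begin{lem}\label{lem:improve}
There are $t_0,\delta>0$ such that, for $0\leq t\leq t_0$, every admissible pair with $\|\K(c)\|_q\leq\delta$ has $\N(c)<\N_0$.
\end{lem}

\begin{proof}
Let $c_i$ be admissible pairs of one kind, with $t_i\to0$ and $\|\K(c_i)\|_q\to0$. By Uhlenbeck's compactness theorem~\cite{Uhl82}, after unitary gauge transformations a subsequence converges weakly in its Sobolev class, and uniformly, to a pair $c=(A,\varphi)$. This pair is flat or integrable for $t=0$ and has $\K=0$. By Theorem~\ref{thm:vanishing} and Lemma~\ref{lem:regular} it belongs to $\sK$, and we may assume it smooth. It suffices to show that $\N(c_i)\to\N(c)$.

In the flat case, $d_{A_i}\psi_i=0$ and $d_{A_i}^*\psi_i=\K(c_i)+O(t_i)$ in $L^q$. Thus $(d_A+d_A^*)(\psi_i-\psi)\to0$ in $L^q$, so $\psi_i$ and $\varphi_i$ converge in $W^{1,q}$. The curvatures $F_{A_i}=-\psi_i\wedge\psi_i$ converge uniformly.

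In the integrable case we may also arrange the Coulomb condition $d_A^*a_i=0$ for $a_i=A_i-A$~\cite[Theorem~F]{Weh04}. The coefficients of $\Db-\bar\partial_{A_i}$ are $O(t_i)$ in $W^{1,q}$. So~\eqref{eq:integrable} gives $F_{A_i}^{0,2}\to0$ in $L^q$ and $\bar\partial_{A_i}\varphi_i\to0$ in $W^{1,q}$. Moreover $\Lambda F_{A_i}\to\Lambda F_A$ in $L^q$. The operator $a\mapsto(d_A^*a,\Lambda d_Aa,(d_Aa)^{0,2})$ has injective symbol on skew-Hermitian forms, so $a_i\to0$ in $W^{1,q}$. Then $\bar\partial_A(\varphi_i-\varphi)\to0$ in $W^{1,q}$, and $\varphi_i\to\varphi$ in $W^{2,q}$.
\end{proof}

\begin{prop}\label{prop:existence}
After decreasing $t_0$ and $\delta$, the following holds for $0\leq t\leq t_0$. If $c$ is admissible and $\|\K(c)\|_q\leq\delta$, then there is a $t$-harmonic pair $c'$ on the same bundle with $\N(c')<\N_0$. In case \textup{(i)}, $c'$ has the same character as $c$. In case \textup{(ii)}, there is a nonzero morphism $c\to c'$ of class $W^{2,q}$.
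\end{prop}

\begin{proof}
Let $\mathscr X$ be the set of admissible pairs of the same kind as $c$ that have the same character in case (i), or receive a nonzero $W^{2,q}$ morphism from $c$ in case (ii).

This set is closed under weak limits. The flatness and integrability equations are linear in the highest derivatives, the character and $\sigma$ are continuous under uniform convergence, and $\N$ is lower semicontinuous. A morphism $u\colon c\to c'$ satisfies a linear system
\begin{equation}\label{eq:hom}
 \partial_{\bar j}u-(\partial_{p_i}\mu_{t,j})(\varphi')\,\partial_iu+b_j'u-ub_j=0,
\end{equation}
where $b_j,b_j'\in W^{1,q}$ are the terms of order zero in the two operators $\Db_j$. Its symbol is injective. Morphisms normalized by $\|u\|_q=1$ are therefore bounded in $W^{2,q}$ along a weakly convergent sequence, and subconverge to a nonzero morphism.

By Uhlenbeck's theorem, $\|\K\|_q$ attains its minimum on $\mathscr X$ at some $c'$. The minimum is at most $\delta$, so $\N(c')<\N_0$ by Lemma~\ref{lem:improve}.

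We claim that $\K(c')$ is orthogonal to $\mathfrak h_{c'}$. In the flat case this follows from $(\K,u)=\langle\eta,d_Au\rangle$. In the integrable case, $\mathfrak h_{c'}$ is spanned by the orthogonal projections $\Pi$ that it contains, and
\[
 (\K(c'),\Pi)=-\frac{2\pi}{(n-1)!}\,c_1(\im\Pi)\cdot[\omega]^{n-1}.
\]
The intersection number is an integer of size $O(\delta)$, so it vanishes.

Lemma~\ref{lem:linear} now gives $s$ with $\cL s=\K(c')$. For small $\tau>0$ the pair $c'^{\,\exp(-\tau s)}$ lies in $\mathscr X$, because $\N(c')<\N_0$. Its value of $\K$ is $(1-\tau)\K(c')+o(\tau)$ in $L^q$. Minimality forces $\K(c')=0$. Then $c'$ is $t$-harmonic, by Lemma~\ref{lem:regular} in case (i) and by Theorem~\ref{thm:vanishing} in case (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\mathcal B=\{\sigma_0\leq R+1\}\subset\MB$. For $\rho\in\mathcal B$ with classical harmonic bundle $(A,\theta)$, solve $\Phi+\Phi^*=\theta+\theta^*$ for $\varphi$. Then $\varphi=\theta+O(t)$ in $C^1$, uniformly in $\rho$. So $(A,\varphi)$ is an admissible flat pair with $\K=O(t)$.

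Propositions~\ref{prop:existence} and~\ref{prop:morphisms} give a unique $t$-harmonic pair $c_t(\rho)$ with monodromy $\rho$ and $\sup|\varphi|\leq\max(C,\N_0)$. By uniqueness and Lemma~\ref{lem:regular}, it depends continuously on $(t,\rho)\in[0,t_0]\times\mathcal B$. Hence it has $\sup|\varphi|<C$ for small $t$, and
\begin{equation}\label{eq:sigma}
 \sigma_t(\rho):=\sigma(c_t(\rho))\longrightarrow\sigma_0(\rho)\quad\text{uniformly on }\mathcal B\text{ as }t\to0 .
\end{equation}
By Lemma~\ref{lem:bound}, every member of $\cH_t$ is some $c_t(\rho)$ with $\sigma_0(\rho)<R+1$. Thus monodromy and $c_t$ are inverse homeomorphisms between $\cH_t$ and the open set $\mathcal U_t=\{\sigma_0<R+1,\ \sigma_t<R\}$. The inclusions follow from~\eqref{eq:sigma}.
\end{proof}

\section{Lagrangian sheaves}\label{sec:sheaves}
The projection $\pi\colon M_t\to L$ is not holomorphic in general, but a spectral correspondence holds in the real analytic category. We construct it and then compare the topologies on its two sides.

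\subsection{The spectral correspondence}
Let $\cA$ be the sheaf of real analytic functions on $M_t$ that are holomorphic in $p$. A \emph{$t$-Higgs bundle} is a real analytic complex vector bundle $V$ on $L$ with an analytic field $\varphi$ and an analytic operator $\Db=d\bar z^j\Db_j$. We require that the $\varphi_i$ commute and have joint spectrum in $M_t$, and that the $\Db_j$ commute and satisfy~\eqref{eq:leibniz}.

\begin{prop}\label{prop:spectral}
The functor $\sF\mapsto V=\pi_*(\cA\otimes_{\cO}\sF)$ is an equivalence from compactly supported coherent sheaves on $M_t$ for which $V$ is locally free to $t$-Higgs bundles. The support of $\sF$ is the joint spectrum of $\varphi$, and $\sF$ is Cohen--Macaulay of dimension $n$. The complex of real analytic $V$-valued $(0,\bullet)$-forms, with differential $\Db$, computes $H^\bullet(M_t,\sF)$.
\end{prop}

\begin{proof}
The stalks of $\cA$ are rings of convergent series in the $3n$ independent variables $(z,\bar z,p)$. If $y$ are holomorphic coordinates on $M_t$, then $(y,\bar z)$ is another such system of variables, in which $\xi_j=\partial/\partial\bar z^j$. Locally, $\cO\subset\cA$ is thus the inclusion of function rings for a holomorphic submersion.

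We use Deligne's theorem on such submersions~\cite[Th\'eor\`eme~I.2.23]{Del70}. It states that pullback and horizontal sections are locally inverse equivalences between coherent sheaves on the base and coherent sheaves with an integrable relative connection, and that the relative de Rham complex resolves the horizontal sections. So coherent $\cO$-modules $\sF$ are equivalent to coherent $\cA$-modules $\mathscr S=\cA\otimes\sF$ with commuting operators $\Db_j$ lifting the $\xi_j$.

A compact support is finite over $L$, since the fibers of $\pi$ are balls. The usual spectral correspondence, applied to a complexification of $L$, identifies such modules $\mathscr S$ with coherent real analytic sheaves $V=\pi_*\mathscr S$ carrying commuting endomorphisms $\varphi_i$ with spectrum in $M_t$. The inverse is $\mathscr S=\cA\otimes_{C^\omega_L[p]}V$. Operators on $V$ satisfying~\eqref{eq:leibniz} extend to $\mathscr S$ by
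\[
 \Db_j(g\otimes s)=\xi_jg\otimes s+g\otimes\Db_js .
\]
This proves the equivalence and the description of the support.

If $V$ is locally free, then $\mathscr S$ is Cohen--Macaulay of dimension $2n$, so $\sF$ is Cohen--Macaulay of dimension $n$. Finally, push the relative de Rham resolution forward to $L$. This is exact because the support is finite over $L$, and real analytic vector bundles have no higher cohomology~\cite{Gra58}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Lemmas~\ref{lem:types} and~\ref{lem:regular}, $(E\otimes\kappa,\varphi,\Db)$ is a $t$-Higgs bundle. Let $\sF(c)$ be the corresponding sheaf on $M_t\subset M$, extended by zero. The statement on morphisms follows from Propositions~\ref{prop:spectral} and~\ref{prop:morphisms}(2).

It remains to show that the support is Lagrangian. Off a proper real analytic subset of $L$, the joint eigenvalues of $\varphi$ are smooth local sections $\alpha$ of $\pi$, with smooth spectral projections $\Pi$. Then $\tr(\Phi\Pi)=\rank(\Pi)\,\alpha^*\lambda_t$. This form is closed, because $d_A\Phi=0$, $\Phi$ commutes with $\Pi$, and $d_A\Pi$ is off-diagonal. So $d\lambda_t$ vanishes on the graphs of these sections. Their union is dense in the support, which has pure dimension $n$ and is finite over $L$.
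\end{proof}

\subsection{Convergence of sheaves}
From now on $M$ is projective. As in~\cite{DEL97,Zha25}, let $\mathfrak M\to\mathbb A^1$ be the blowup of $M\times\mathbb A^1$ along $L\times\{0\}$. After replacing $H$ by a power, the twist $\cO(1)$ of $H$ by minus the exceptional divisor embeds $\mathfrak M$ in $\mathbb P^d\times\mathbb A^1$. Away from the strict transform of $M\times\{0\}$, the exceptional divisor is $\{t=0\}$. There $\cO(1)$ is the pullback of $H$, and the central fiber is the normal bundle of $L$.

The map $(x,p,t)\mapsto(e(x,tp),t)$ lifts to a real analytic open embedding of $\bigcup_tM_t$ in $\mathfrak M$, holomorphic in $(p,t)$. It identifies $M_0=T^*L$ with the normal bundle. We say that sheaves $\sF_i$ on the fibers of $\mathfrak M$ \emph{converge} to $\sF$ if, for large $i$, they are represented by points of a relative Quot scheme that converge to a point representing $\sF$.

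\begin{lem}\label{lem:toquot}
Let $c_i$ be $t_i$-harmonic pairs as in Lemma~\ref{lem:regular}, with $(t_i,c_i)\to(t,c)$ smoothly, where $t\geq0$. Then $\sF(c_i)$ converges to $\sF(c)$.
\end{lem}

\begin{proof}
Trivialize $\cO(1)$ over the preimages of a finite cover of $L$, shrinking $\varepsilon_0$ if necessary, with transition functions $g(x,p,t)$. The $t_i$-Higgs bundle of $\sF(c_i)(m)$ is obtained by regluing $E\otimes\kappa$ with the matrices $g(x,\varphi,t_i)^m$, where $\varphi$ is the field of $c_i$. For fixed $m$, these bundles and their operators $\Db$ converge smoothly.

The complexes of Proposition~\ref{prop:spectral} are elliptic, since their symbols are $O(t)$-close to the Dolbeault symbol. Hodge theory for analytic metrics shows that smooth and analytic forms give the same cohomology. Hence $\chi(\sF(c_i)(m))$ is eventually equal to $\chi(\sF(c)(m))$, and each $h^k$ is upper semicontinuous along the sequence.

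Choose $m$ such that $\sF(c)$ is $m$-regular. For large $i$, the sheaf $\sF(c_i)$ has the same Hilbert polynomial $P$ and is also $m$-regular. For $l\geq0$, the spaces $H^0(\sF(c_i)(m+l))$ are then kernels of constant dimension of convergent elliptic operators, so they converge. A form of degree $l$ on $\mathbb P^d$ is locally a function of $(x,p,t)$, and it acts on sections by substituting $\varphi$ for $p$. So, for convergent bases of $H^0(\sF(c_i)(m))$, the surjections
\[
 \C^{P(m)}\otimes H^0(\mathbb P^d,\cO(l))\longrightarrow H^0(\sF(c_i)(m+l))
\]
converge. For large $l$ this is convergence in the Grassmannian embedding of the Quot scheme.
\end{proof}

\begin{lem}\label{lem:fromquot}
Let $\sF_i$ be sheaves on the fibers over $t_i>0$ that converge to $\sF(c)$, where $c$ is $0$-harmonic. For large $i$, $\sF_i$ corresponds to a $t_i$-Higgs bundle. It is induced by a smooth integrable pair $c_i$, and $c_i\to c$ smoothly.
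\end{lem}

\begin{proof}
Let $S$ be a small neighborhood of the limit point in the reduced Quot scheme. By properness, the universal sheaf over $S$ is supported in $\bigcup_tM_t$. Apply the functor of Proposition~\ref{prop:spectral} with $S$ as a holomorphic parameter. The result is a coherent sheaf on the product of $S$ with a complexification of $L$. It is flat over $S$ and commutes with base change, because it is obtained by a flat pullback and a finite pushforward. It is locally free at the limit parameter, hence also nearby.

In local frames, $\varphi$ and the coefficients of $\Db$ are holomorphic on this product. After identifying the smooth bundles with $E\otimes\kappa$, they therefore converge smoothly. Keep the metric of $E$ and take the unitary connections given by Section~\ref{sec:pairs}.
\end{proof}

\section{Moduli spaces}\label{sec:moduli}
We now identify the sheaves that come from harmonic pairs. By~\cite[Theorem~1.21]{Sim94a}, semistable sheaves with a fixed Hilbert polynomial on the fibers of $\mathfrak M$ have a moduli space that is projective over $\mathbb A^1$. It is a good quotient of an open subset of a Quot scheme, and the closed orbits are the polystable sheaves. Over an affine open subset of a good quotient, the Kempf--Ness set consists of points with closed orbits and maps properly onto the quotient~\cite{Nee85,Sch89}. Hence every sequence of polystable sheaves with $t_i\to0$ has a subsequence converging to a polystable sheaf on the central fiber.

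\begin{lem}\label{lem:semistable}
For small $t>0$ and every $t$-harmonic pair $c$ of rank at most $r$ with $\sup|\varphi|\leq\max(C,\N_0)$, the sheaf $\sF(c)$ is semistable with Hilbert polynomial $\rank(c)P_\kappa$.
\end{lem}

\begin{proof}
This holds at $t=0$ by Theorem~\ref{thm:classical}(2). Semistability is open in flat families, so Lemmas~\ref{lem:regular} and~\ref{lem:toquot} exclude a sequence of counterexamples with $t\to0$.
\end{proof}

\begin{prop}\label{prop:stable}
For small $t>0$, let $\sF$ be a stable sheaf on $M$, supported in $e(\{|p|\leq tR\})$, with Hilbert polynomial $r'P_\kappa$ for a rational number $0<r'\leq r$. Then $\sF\cong\sF(c)$ for a $t$-harmonic pair $c$ of rank $r'$ with $\sup|\varphi|<C$.
\end{prop}

\begin{proof}
Suppose that $\sF_i$ are counterexamples with $t_i\to0$. Multiplicities are integers, so only finitely many $r'$ occur. After passing to a subsequence, $r'$ is constant and $\sF_i$ converges to a polystable sheaf $\sF_0$. By flatness, every point of the support of $\sF_0$ is a limit of points in the supports of the $\sF_i$. So $\sF_0$ is supported in $\{|p|\leq R\}\subset T^*L$. It is therefore the spectral sheaf of a Gieseker polystable Higgs sheaf $(E_0\otimes\kappa,\theta)$, with $E_0$ torsion-free.

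Since $\ch(\kappa)\operatorname{td}(L)=\widehat A(L)$, the Hilbert polynomial gives
\[
 \int_L\bigl(\ch(E_0)-r'\bigr)e^{mH}\widehat A(L)=0\qquad\text{for all }m .
\]
The class $\widehat A(L)$ has no component in $H^2(L)$. The three leading coefficients thus give $\rank E_0=r'$, $\ch_1(E_0)\cdot H^{n-1}=0$ and $\ch_2(E_0)\cdot H^{n-2}=0$.

The reflexive hull $E_0^{\vee\vee}$ is slope semistable and has $\ch_2\cdot H^{n-2}\geq0$. By Theorem~\ref{thm:classical}(3), it is an iterated extension of stable Higgs bundles with vanishing Chern classes. Then $E_0^{\vee\vee}\otimes\kappa$ has Hilbert polynomial $r'P_\kappa$, so $E_0=E_0^{\vee\vee}$. The extension gives a Jordan--H\"older filtration of the polystable sheaf $\sF_0$, so it splits. By Theorem~\ref{thm:classical}(2), $\sF_0=\sF(c_0)$ for some $c_0\in\sK$.

Lemma~\ref{lem:fromquot} gives integrable pairs $c_i\to c_0$ inducing $\sF_i$. For large $i$ they are admissible and $\|\K(c_i)\|_q\leq\delta$. Proposition~\ref{prop:existence} gives a $t_i$-harmonic pair $c_i'$ and a nonzero morphism $c_i\to c_i'$. In analytic frames, \eqref{eq:hom} is an analytic system with injective symbol, so the morphism is analytic. It defines a nonzero map $\sF_i\to\sF(c_i')$.

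The source is stable, and by Lemma~\ref{lem:semistable} the target is semistable with the same Hilbert polynomial. So the map is an isomorphism. In particular $\sigma(c_i')\leq R$, and Lemma~\ref{lem:bound} gives $\sup|\varphi|<C$. This contradicts the choice of $\sF_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $c$ be $t$-harmonic of rank at most $r$, with $\sup|\varphi|\leq C$, $\sigma\leq R$ and irreducible monodromy. The semistable sheaf $\sF(c)$ contains a stable sheaf with the same reduced Hilbert polynomial. By Proposition~\ref{prop:stable} this subsheaf is some $\sF(c')$. Theorem~\ref{thm:B} gives a nonzero map $\rho(c')\to\rho(c)$, which is surjective. Hence $\rank c'\geq\rank c$, and $\sF(c)=\sF(c')$ is stable. By Proposition~\ref{prop:morphisms}(1), $\sF(c)$ is polystable for arbitrary monodromy, and it is stable exactly when $\rho(c)$ is irreducible.

Define $\cH_t^{\leq}$ like $\cH_t$, but with $\sigma\leq R$. It is compact by Lemma~\ref{lem:regular}. The map $\cH_t^{\leq}\to\cN$ is continuous by Lemma~\ref{lem:toquot}, and injective by Theorem~\ref{thm:B} and Proposition~\ref{prop:morphisms}(3). It is therefore a homeomorphism onto its image.

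Apply Proposition~\ref{prop:stable} to the stable summands of a polystable sheaf, and Lemma~\ref{lem:bound} to the direct sum of the resulting pairs. This shows that the image consists of all points of $\cN$ supported in $e(\{|p|\leq tR\})$. Restricting to $\sigma<R$ gives $\cH_t\cong\cN_{tR}$. The automorphism groups agree by Theorem~\ref{thm:B}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Take $R=4$, and choose $t$ so small that $|\sigma_t-\sigma_0|<1$ in~\eqref{eq:sigma}. Identify $\mathcal U_t$ with $\cN_{4t}$. Then
\[
 Z\subset\{\sigma_0<1\}\subset\cN_{2t}\subset\{\sigma_0<3\}\subset\cN_{4t}.
\]
By Theorem~\ref{thm:classical}(1), the map $\rho\mapsto(1-\sigma_0(\rho))^{-1}\cdot\rho$ is a homeomorphism from $\{\sigma_0<1\}$ onto $\MB$. This proves the first assertion. The same action shows that $\{\sigma_0<1\}\subset\{\sigma_0<3\}$ is a homotopy equivalence.

The maximum of $|p|$ on the support of a sheaf is the function $t\sigma_t$ near $Z$, so it is continuous. It is also subanalytic, because a compact semialgebraic subset of the Quot scheme maps onto $\cN$, the universal support is algebraic, and $|p|^2$ is real analytic. By subanalytic triangulation and triviality~\cite[Chapters~8--9]{vdD98}, the inclusion $Z\subset\cN_\varepsilon$ is a homotopy equivalence for all small $\varepsilon$. Hence so is $\cN_{2t}\subset\cN_{4t}$ for small $t$.

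The middle inclusion $\cN_{2t}\subset\{\sigma_0<3\}$ now has both a left and a right homotopy inverse. Therefore $Z\simeq\cN_{2t}\simeq\MB$.
\end{proof}

\begin{rem}
In rank one, a $t$-harmonic pair is a flat unitary line bundle together with a section $\varphi$ of $\pi$ such that $\varphi^*\lambda_t$ is closed. The graph of $\varphi$ is a complex Lagrangian $L'$, and~\eqref{eq:Dbar} defines the twist of the flat bundle by $K_{L'}^{1/2}$. Theorem~\ref{thm:A} then parametrizes the Lagrangian deformations of $L$ by an open subset of $H^1(L,\R)$, in agreement with Voisin's unobstructedness theorem~\cite{Voi92}.
\end{rem}

\begin{thebibliography}{Sim94b}

\bibitem[BM87]{BM87}
A.~Beauville and J.-Y.~M\'erindol, \emph{Sections hyperplanes des surfaces K3}, Duke Math. J. \textbf{55} (1987), 873--878.

\bibitem[Cao26]{Cao26}
S.~Cao, \emph{Stratification of the universal moduli space of $\mathrm{SL}_r(\C)$-Higgs bundles}, arXiv:2610.00378.

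\bibitem[Cor88]{Cor88}
K.~Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. \textbf{28} (1988), 361--382.

\bibitem[DS07]{DS07}
A.~D'Agnolo and P.~Schapira, \emph{Quantization of complex Lagrangian submanifolds}, Adv. Math. \textbf{213} (2007), 358--379.

\bibitem[Del70]{Del70}
P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem[DEL97]{DEL97}
R.~Donagi, L.~Ein, and R.~Lazarsfeld, \emph{Nilpotent cones and sheaves on K3 surfaces}, Contemp. Math. \textbf{207} (1997), 51--61.

\bibitem[Don87]{Don87}
S.~K.~Donaldson, \emph{Twisted harmonic maps and the self-duality equations}, Proc. London Math. Soc. (3) \textbf{55} (1987), 127--131.

\bibitem[FT21]{FT21}
V.~Fock and A.~Thomas, \emph{Higher complex structures}, Int. Math. Res. Not. (2021), no.~20, 15873--15893.

\bibitem[Gab81]{Gab81}
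O.~Gabber, \emph{The integrability of the characteristic variety}, Amer. J. Math. \textbf{103} (1981), 445--468.

\bibitem[Gra58]{Gra58}
H.~Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. \textbf{68} (1958), 460--472.

\bibitem[Hit87]{Hit87}
N.~J.~Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. (3) \textbf{55} (1987), 59--126.

\bibitem[KR10]{KR10}
A.~Kapustin and L.~Rozansky, \emph{Three-dimensional topological field theory and symplectic algebraic geometry II}, Commun. Number Theory Phys. \textbf{4} (2010), 463--549.

\bibitem[Kon17]{Kon17}
M.~Kontsevich, \emph{Twistor families of categories}, lecture at the conference Analyse Complexe, G\'eom\'etrie Complexe et Applications, 11 December 2017.

\bibitem[KS24]{KS24}
M.~Kontsevich and Y.~Soibelman, \emph{Holomorphic Floer theory I: exponential integrals in finite and infinite dimensions}, arXiv:2402.07343.

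\bibitem[KRT23]{KRT23}
G.~Kydonakis, C.~Reid, and A.~Thomas, \emph{Fock bundles and Hitchin components}, arXiv:2310.04377.

\bibitem[Lan15]{Lan15}
A.~Langer, \emph{Bogomolov's inequality for Higgs sheaves in positive characteristic}, Invent. Math. \textbf{199} (2015), 889--920.

\bibitem[Mla26]{Mla26}
B.~Mladenov, \emph{Differential graded categories in holomorphic symplectic geometry}, arXiv:2604.06630.

\bibitem[Moc22]{Moc22}
T.~Mochizuki, \emph{Periodic monopoles and difference modules}, Lecture Notes in Math. 2300, Springer, 2022.

\bibitem[Mor58]{Mor58}
C.~B.~Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I}, Amer. J. Math. \textbf{80} (1958), 198--218.

\bibitem[Nee85]{Nee85}
A.~Neeman, \emph{The topology of quotient varieties}, Ann. of Math. \textbf{122} (1985), 419--459.

\bibitem[Sam86]{Sam86}
J.~H.~Sampson, \emph{Applications of harmonic maps to K\"ahler geometry}, Contemp. Math. \textbf{49} (1986), 125--134.

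\bibitem[Sch89]{Sch89}
G.~W.~Schwarz, \emph{The topology of algebraic quotients}, Topological methods in algebraic transformation groups, Progr. Math. 80, Birkh\"auser, 1989, 135--151.

\bibitem[Sim92]{Sim92}
C.~T.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992), 5--95.

\bibitem[Sim94a]{Sim94a}
C.~T.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES \textbf{79} (1994), 47--129.

\bibitem[Sim94b]{Sim94b}
C.~T.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES \textbf{80} (1994), 5--79.

\bibitem[Siu80]{Siu80}
Y.-T.~Siu, \emph{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. \textbf{112} (1980), 73--111.

\bibitem[Uhl82]{Uhl82}
K.~Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.

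\bibitem[vdD98]{vdD98}
L.~van den Dries, \emph{Tame topology and o-minimal structures}, London Math. Soc. Lecture Note Ser. 248, Cambridge Univ. Press, 1998.

\bibitem[Voi92]{Voi92}
C.~Voisin, \emph{Sur la stabilit\'e des sous-vari\'et\'es lagrangiennes des vari\'et\'es symplectiques holomorphes}, Complex projective geometry, London Math. Soc. Lecture Note Ser. 179, Cambridge Univ. Press, 1992, 294--303.

\bibitem[Weh04]{Weh04}
K.~Wehrheim, \emph{Uhlenbeck compactness}, EMS Series of Lectures in Mathematics, European Mathematical Society, 2004.

\bibitem[Zha25]{Zha25}
Y.~Zhao, \emph{Moduli of sheaves and deformation to the normal cone}, arXiv:2511.17700.

\end{thebibliography}
\end{document}
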